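\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ew}{\varnothing}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\title{The Burnside problem and the root problem\\ in automorphism groups of shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A method is given for storing a word on two stacks, so that both the beginning of the word and its first non-blank letter can be rewritten at the tops of the stacks. We use it to embed every finitely generated group of bounded automata in the automorphism group of the full shift, and in the Brin-Thompson group $2V$. These groups therefore contain infinite finitely generated torsion groups and groups of intermediate growth. We then construct, for each $p\ge 2$, an embedding of $\ZZ[1/p]$ in the automorphism group of every non-trivial mixing shift of finite type. This answers a question asked by Boyle, Lind and Rudolph in 1988.
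\end{abstract}

\section{Introduction}

The automorphisms of a full shift, or reversible cellular automata, were first studied as a group by Hedlund and his collaborators \cite{Hed}. In 1988 Boyle, Lind and Rudolph \cite{BLR} made a systematic study of $\Aut(Y)$, where $Y$ is a mixing shift of finite type. (Throughout, $Y$ denotes such a shift with more than one point.) Kim and Roush \cite{KR} proved that $\Aut(Y)$ contains the automorphism group of every full shift. Many subgroups are known, among them all finite groups and all countable free groups, and Salo \cite{Sal} showed that the Tits alternative fails. There are few known restrictions. The main ones, proved in \cite{BLR}, are that $\Aut(Y)$ is residually finite and that its finitely generated subgroups have solvable word problem.

Residual finiteness excludes $\mathbb{Q}$, but it does not exclude $\ZZ[1/p]$. Boyle, Lind and Rudolph \cite[Section 3]{BLR} asked whether $\Aut(Y)$ contains $\ZZ[1/p]$ for some prime $p$, and whether an element of infinite order can have roots of infinitely many orders. We call this the \emph{root problem}. Residual finiteness also leaves open the \emph{Burnside problem} for $\Aut(Y)$: must a finitely generated torsion subgroup be finite? To the best of our knowledge neither problem has been solved, and no subgroup of intermediate growth has been found.

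Here we solve both problems. Theorem \ref{thm:bounded} shows that $\Aut(Y)$ contains every finitely generated group of bounded automata. In particular it contains the Grigorchuk group, an infinite torsion group of intermediate growth. Theorem \ref{thm:roots} shows that $\Aut(Y)$ contains $\ZZ[1/p]$ for every $p\ge2$. The same construction applies to the groups $dV$ of Brin \cite{Brin}. We find that $2V$ contains all finitely generated groups of bounded automata, as well as R\"over's simple group, and that $3V$ contains the Baumslag-Solitar groups $BS(1,n)$.

Our approach has parallels with the solution of the power conjugacy problem in the Higman-Thompson groups, due to Barker, Duncan and Robertson \cite{BDR} and based on work of Higman \cite{Hig}. Two features of their orbit-sharing test are relevant. First, points are written as words in descending operations over a basis, and a long initial power of a characteristic multiplier is set aside, since it does not affect the computation. Secondly, an orbit is cut into components separated by finite \emph{ponds}, and the exponent which joins two points is found by adding the width of a pond to displacements inside components. Both have analogues here, though we use none of the results of \cite{BDR}. A second stack lets us set aside an initial run of blanks physically. Ponds whose sizes do not depend on the orbit let us compute very large powers of a permutation in boundedly many steps.

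The closest earlier work is that of Callard and Salo \cite{CS}, who found distorted elements in the automorphism group of a full shift and in $2V$. They use the aperiodic Turing machine of Cassaigne, Ollinger and Torres-Avil\'es \cite{COT}. The nested way in which we lay out a word is akin to the recursion in that machine, which goes back to Hooper \cite{Hoo}. The passage from Turing machines to cellular automata and to $2V$ is well known \cite{KO,BKS,BB}. Matte Bon \cite{MB} embedded the Grigorchuk group in the topological full group of a minimal subshift. There the hierarchy on which the group acts is supplied by the subshift, whereas on a full shift every tape has to be accounted for. The reduction of bounded automata to mother groups is due to Bartholdi, Kaimanovich and Nekrasovych \cite{BKN}.

One stack would not be enough. In Thompson's group $V=1V$, finitely generated torsion subgroups are finite \cite{Rov} and there are no subgroups of intermediate growth \cite{BDPR}. Subgroups of $dV$ have recently been considered by Kojima and Sheng \cite{KS}. As we recall it, their announcement includes an embedding of $\mathbb{Q}$ in $2V$ and an extension of R\"over's theorem to all $dV$. We have not checked this against their text, but Corollary \ref{cor:burnside} rules out any such extension for $d\ge2$. We do not decide whether $BS(1,n)$ embeds in $2V$, or in $\Aut(Y)$; for the latter question see \cite{CFKP}.

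Section \ref{sec:local} sets up local maps on two stacks and relates them to $\Aut(Y)$ and $dV$. Section \ref{sec:fold} describes how words are stored. Section \ref{sec:burnside} treats the Burnside problem and the Brin-Thompson groups. Section \ref{sec:roots}, which is independent of Section \ref{sec:burnside}, treats the root problem. The principal steps are:
\begin{itemize}
\item Lemma \ref{lem:free}, which shows that every admissible configuration stores exactly one word;
\item Lemma \ref{lem:key}, which locates the first non-blank letter of this word at the top of a stack;
\item Lemma \ref{lem:ponds}, which cuts the orbits of a certain permutation into components and ponds; and
\item Algorithm \ref{alg:root}, which extracts the roots of that permutation.
\end{itemize}

\section{Local maps}\label{sec:local}

Maps act on the left. We write $X^*$ and $X^\omega$ for the sets of finite and right-infinite words over $X$, and $\ew$ for the empty word.

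\subsection{Configurations}

Let $Q$ and $X$ be non-empty finite sets, with $|X|\ge2$. A \emph{configuration} is a triple $c=(q,L,R)$ in $\cK=Q\times X^*\times X^*$. It has \emph{state} $q$, \emph{stacks} $L$ and $R$, and \emph{size} $|L|+|R|$. The top of a stack is its first letter. For a pair of words $T=(L',R')$ we put $cT=(q,LL',RR')$.

\begin{definition}
The pair $(c,T)$ is $\rho$\emph{-safe} if $|L|\ge\rho$ or $L'=\ew$, and also $|R|\ge\rho$ or $R'=\ew$. A set $D\subseteq\cK$ is \emph{local of radius} $\rho$ if $c\in D\Leftrightarrow cT\in D$ for all $\rho$-safe pairs $(c,T)$. A map $f:D\to\cK$ is \emph{local of radius} $\rho$ if $D$ is, and $f(cT)=f(c)T$ for all $\rho$-safe pairs with $c\in D$.
\end{definition}

Thus a local map reads and rewrites only the state and the top $\rho$ letters of each stack. The radius may always be increased.

\begin{lemma}\label{lem:local}
Let $f$ and $g$ be local maps of radii $\rho$ and $\rho'$.
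\begin{enumerate}
\item Each stack of $f(c)$ is at most $\rho$ letters shorter than the corresponding stack of $c$.
\item The composite $gf$ is local of radius $\rho+\rho'$. The preimage under $f$ of a local set is local.
\item The fixed set of $f$ is local, and so are finite Boolean combinations of local sets.
\item A map is local if its domain is a finite union of local sets, on each of which it agrees with a local map.
\end{enumerate}
\end{lemma}
\begin{proof}
Truncate each stack of $c$ to at most $\rho$ letters. This gives $c=c_0T_0$ with $(c_0,T_0)$ $\rho$-safe, so $f(c)=f(c_0)T_0$ and part 1 follows. Consequently, if $(c,T)$ is $(\rho+\rho')$-safe then $(f(c),T)$ is $\rho'$-safe, which gives part 2. For part 3 note that $f(c)T=cT$ if and only if $f(c)=c$. The other assertions follow on taking the largest of the radii involved.
\end{proof}

Let $\cL(Q,X)$ be the group of size-preserving permutations $f$ of $\cK$ such that $f$ and $f^{-1}$ are local.

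\subsection{Automorphisms of shifts}

The group $\Aut(Y)$ consists of the homeomorphisms of $Y$ which commute with the shift. The following theorem allows us to use any alphabet we please.

\begin{theorem}[\cite{KR}]\label{thm:KR}
For every finite alphabet $\Sigma$ and every mixing shift of finite type $Y$ with more than one point, $\Aut(\Sigma^\ZZ)$ embeds in $\Aut(Y)$.
\end{theorem}

\begin{proposition}[cf. \cite{KO,BKS}]\label{prop:CA}
The group $\cL(Q,X)$ embeds in $\Aut(Y)$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the disjoint union of $Q$ and two copies of $X$, whose elements we call \emph{heads}, \emph{left letters} and \emph{right letters}. We display $(q,L,R)$ as the reverse of $L$ in left letters, followed by $q$, followed by $R$ in right letters.

Let $\xi\in\Sigma^\ZZ$. The \emph{zone} of an occurrence of a head in $\xi$ is the interval made up of the head, the maximal run of left letters immediately before it, and the maximal run of right letters immediately after it. Zones may be infinite, and distinct zones are disjoint. A $\rho$\emph{-window} is a finite subinterval of a zone, containing the head, which on each side either reaches the end of the zone or extends at least $\rho$ letters from the head.

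Let $f\in\cL(Q,X)$ have radius $\rho$. To form $\hat f(\xi)$, choose a $\rho$-window in every zone and replace the configuration $c$ displayed there by $f(c)$. This is possible as $f$ preserves size. By locality, enlarging a window does not alter the result, so $\hat f$ is independent of the choice of windows and of $\rho$. Taking the smallest windows, we see that each letter of $\hat f(\xi)$ depends only on the letters of $\xi$ within distance $2\rho$. So $\hat f$ is continuous and commutes with the shift.

The zones of $\hat f(\xi)$ are the same intervals as those of $\xi$. Indeed, the letter immediately before a zone is not a left letter. Either it lies in no zone and is unchanged, or it is the last letter of another zone, and is then a head or a right letter after rewriting. The same reasoning applies at the other end.

By Lemma \ref{lem:local}.1, a $(\rho+\rho')$-window for $\xi$ is a $\rho'$-window for $\hat f(\xi)$. Hence $\widehat{gf}=\hat g\hat f$, and $f\mapsto\hat f$ is a homomorphism to $\Aut(\Sigma^\ZZ)$. It is injective because every configuration is displayed by a finite zone of some $\xi$. Now apply Theorem \ref{thm:KR}.
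\end{proof}

\subsection{The Brin-Thompson groups $dV$}

A map between clopen subsets of $Q\times(X^\omega)^d$ is a \emph{prefix map} if near each point it has the form
\[(q,u_1\zeta_1,\ldots,u_d\zeta_d)\mapsto(q',v_1\zeta_1,\ldots,v_d\zeta_d),\]
for fixed $q,q'\in Q$ and $u_i,v_i\in X^*$. The group $dV$ consists of the bijective prefix maps of $(\{0,1\}^\omega)^d$.

\begin{lemma}\label{lem:dV}
The group of bijective prefix maps from a clopen subset of $Q\times(X^\omega)^d$ to itself embeds in $dV$.
\end{lemma}
\begin{proof}
Extend the maps by the identity. Encode $X$ and $Q$ by complete binary prefix codes, and put the code of the state at the front of the first coordinate. This gives a homeomorphism onto $(\{0,1\}^\omega)^d$ which carries prefix maps to prefix maps.
\end{proof}

A local map $f$ induces a prefix map on configurations with two infinite stacks, by the rule $f(cT)=f(c)T$, where $T\in X^\omega\times X^\omega$ and both stacks of $c$ are long. By Lemma \ref{lem:local} this extension respects composition. So identities between local maps remain true for infinite stacks.

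\section{Folded words}\label{sec:fold}

\subsection{Descending operations}

Fix a non-empty proper subset $O$ of $X$, whose elements are called \emph{blanks}. A word is \emph{solid} if it does not begin with a blank; in particular $\ew$ is solid. Let $Q_0=\{0,1\}\times\{+,-\}$ and write
\[(i;U,V)_+=((i,+),U,V),\qquad (i;U,V)_-=((i,-),V,U).\]
We call $i$ the \emph{flag}, $U$ the \emph{first} stack and $V$ the \emph{second} stack of $(i;U,V)_\eta$. Changing the sign $\eta$ exchanges the names of the two stacks without moving any letters.

\begin{definition}
The configuration $(i;U,V)_\eta$ is \emph{admissible} if $V$ is solid and, when $i=1$, the word $U$ is solid and non-empty. The set of admissible configurations is denoted $\cC$. An admissible configuration is \emph{basic} if $i=0$, $U$ is solid and $|V|\le1$.
\end{definition}

For each letter $y$ we define a \emph{descending operation} $\pi_y:\cC\to\cC$. In the following rules $o$ is a blank, while $t$ and $z$ are not.
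\begin{align}
\pi_o(0;U,V)_\eta&=(0;oU,V)_\eta, \label{P1}\\
\pi_o(1;tU,V)_\eta&=(1;toU,V)_\eta, \label{P2}\\
\pi_z(0;U,V)_\eta&=(1;zU,V)_\eta &&\text{if $U$ is solid,} \label{P3}\\
\pi_z(i;U,V)_\eta&=(0;V,zU)_{-\eta} &&\text{if $i=1$ or $U$ is not solid.} \label{P4}
\end{align}
Each operation increases size by one. For $w=y_1\cdots y_m$ put $\pi_w=\pi_{y_1}\cdots\pi_{y_m}$, so the first letter of $w$ is applied last.

\begin{lemma}\label{lem:free}
The maps $\pi_y$ are injective, and their images partition the set of non-basic elements of $\cC$. Each $\pi_y$ and each $\pi_y^{-1}$ is local. Every element of $\cC$ equals $\pi_w(r)$ for exactly one word $w$ and one basic configuration $r$.
\end{lemma}
\begin{proof}
Let $c=(i;U,V)_\eta$ be admissible. If $i=0$ and $U$ is not solid then $c$ arises from \eqref{P1}, in one way, and from no other rule. If $i=1$, write $U=tU'$. Then $c$ arises only from \eqref{P2} if $U'$ is not solid, and only from \eqref{P3} if $U'$ is solid.

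This leaves the case where $i=0$ and $U$ is solid, for which only \eqref{P4} is available. That rule produces a second stack of length at least two, so it never produces a basic configuration. If $V=zV'$ with $V'\ne\ew$, then $c=\pi_z(i';V',U)_{-\eta}$ for exactly one admissible choice of $i'$: namely $i'=1$ if $V'$ is solid, and $i'=0$ otherwise.

All these rules and tests involve only the state and the top two letters of each stack. The last statement follows by induction on size.
\end{proof}

We say that $\pi_w(r)$ \emph{stores} $w$. The same proof applies to the set $\cC_\infty$ of admissible configurations with two infinite stacks. None of these is basic, so for each $m$ the sets $\pi_w(\cC_\infty)$, with $|w|=m$, partition $\cC_\infty$.

\begin{example}
Let $X=\{0,1\}$, $O=\{0\}$ and $r=(0;\ew,\ew)_+$. The words of length three, in Gray code order, are stored as follows.
\[\begin{array}{cl@{\qquad\qquad}cl}
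000&(0;000,\ew)_+ & 011&(0;0,11)_-\\
100&(0;\ew,100)_- & 111&(1;1,11)_-\\
110&(1;1,10)_-    & 101&(0;\ew,110)_-\\
010&(0;0,10)_-    & 001&(1;100,\ew)_+
\end{array}\]
\end{example}

Every word has exactly one of the forms $u$, $ux$ and $uxyw$, where $u\in O^*$, $x\in X\setminus O$, $y\in X$ and $w\in X^*$. We use these letters with this meaning for the rest of the section. The next lemma shows that the run $u$ never covers $x$ or $y$.

\begin{lemma}\label{lem:key}
If $r=(0;U,V)_\eta$ is basic then
\begin{equation}\label{eq:short}
\pi_u(r)=(0;uU,V)_\eta\quad\text{and}\quad\pi_{ux}(r)=(1;xuU,V)_\eta.
\end{equation}
If $c=(i;U,V)_\eta$ is admissible then
\begin{equation}\label{eq:key}
\pi_{uxy}(c)=\begin{cases}
(0;\,uV,\,xyU)_{-\eta} &\text{if $i=0$, and $y\in O$ or $U$ is solid;}\\
(0;\,uV,\,xtyU')_{-\eta} &\text{if $i=1$, $U=tU'$ and $y\in O$;}\\
(1;\,xuV,\,yU)_{-\eta} &\text{if $y\notin O$, and $i=1$ or $U$ is not solid.}
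\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{P1} and \eqref{P2}, the map $\pi_u$ inserts $u$ at the top of the first stack if the flag is $0$, and just under its top letter if the flag is $1$. So we may assume $u=\ew$, and then \eqref{eq:short} follows from \eqref{P3}. The first line of \eqref{eq:key} is \eqref{P1} or \eqref{P3}, followed by \eqref{P4}. The second is \eqref{P2} followed by \eqref{P4}. The third is \eqref{P4} followed by \eqref{P3}, which applies because $V$ is solid.
\end{proof}

\subsection{Foldable maps}

Let $S$ be a non-empty finite set, thought of as a register. We regard $S\times\cC$ as a set of configurations with state set $S\times Q_0$.

\begin{definition}
The \emph{lift} of a set $D\subseteq S\times X^*$ consists of all $(s,\pi_w(r))$ with $(s,w)\in D$ and $r$ basic. The \emph{lift} of a map $f:D\to S\times X^*$ sends $(s,\pi_w(r))$ to $(s',\pi_{w'}(r))$, where $f(s,w)=(s',w')$. A set or map is \emph{foldable} if its lift is local.
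\end{definition}

Lifts of maps are well defined by Lemma \ref{lem:free}. Lifting respects composites, preimages, fixed sets and Boolean operations. Hence the closure properties in parts 2--4 of Lemma \ref{lem:local} hold with ``foldable'' in place of ``local''.

\begin{proposition}\label{prop:moves}
The following partial maps, and their domains, are foldable.
\begin{enumerate}
\item Replace a given value of the register by another.
\item Replace a given prefix $v$ by a given word of the same length. (The set on which the word equals $v$ is also foldable.)
\item For given $x,x'\notin O$, replace $ux$ by $ux'$, for all $u\in O^*$.
\item For given $x,x'\notin O$ and $y,y'\in X$, replace $uxyw$ by $ux'y'w$, for all $u\in O^*$ and $w\in X^*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part 1 is immediate. Part 2 follows from Lemma \ref{lem:free}, since the lift has the form $\pi_{v'}\pi_v^{-1}$ and the basic configurations form a local set.

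The second stack has length at most one in \eqref{eq:short}, and at least two in \eqref{eq:key}. In the first case the flag distinguishes $u$ from $ux$, and $x$ is at the top of the first stack. This proves part 3.

For part 4 we apply \eqref{eq:key} with $c=\pi_w(r)$. The third line is recognised by its flag. Among configurations with flag $0$, the second line is recognised by the fact that the second letter of the second stack is non-blank and the third is blank; this cannot happen in the first line. Write $U=tU'$, where $t$ is the first letter of $U$, or $t=U'=\ew$ if $U$ is empty. Then $i$, $x$, $y$ and $t$ can be read from the state and the top three letters of the stacks. In each line, the stacks consist of $uV$ and $U'$ with prefixes attached, and these prefixes and the flag depend only on $(i,x,y,t)$. The sign is always $-\eta$. So to pass from $\pi_{uxy}(c)$ to $\pi_{ux'y'}(c)$ it suffices to rewrite the flag and the prefixes. This is a local map of radius $3$.
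\end{proof}

Let $\cF(S,X,O)$ be the group of length-preserving permutations $f$ of $S\times X^*$ such that $f$ and $f^{-1}$ are foldable.

\begin{corollary}\label{cor:embed}
The group $\cF(S,X,O)$ embeds in $\Aut(Y)$.
\end{corollary}
\begin{proof}
Extend each lift by the identity on configurations which are not admissible. This embeds the group in $\cL(S\times Q_0,X)$, and Proposition \ref{prop:CA} applies.
\end{proof}

\section{The Burnside problem}\label{sec:burnside}

\subsection{Groups of bounded automata}

An automorphism $g$ of the rooted tree $X^*$ has \emph{sections} $g|_v$, defined by $g(vw)=g(v)\,g|_v(w)$. It is a \emph{bounded automaton} if it has finitely many distinct sections, and the number of words $v$ of length $m$ with $g|_v\ne1$ is bounded independently of $m$.

\begin{definition}[\cite{BKN}]
Fix $o\in X$. The \emph{mother group} $\cM(X)$ is generated by the automorphisms of $X^*$ of the following two kinds.
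\begin{enumerate}[(A)]
\item Apply a permutation of $X$ to the first letter.
\item Given a permutation $\sigma$ of $X\setminus\{o\}$, and a permutation $\tau_x$ of $X$ for each $x\ne o$, map
\[o^m\mapsto o^m,\qquad o^mx\mapsto o^m\sigma(x),\qquad o^mxyw\mapsto o^m\sigma(x)\tau_x(y)w.\]
\end{enumerate}
\end{definition}

Sections of generators are generators, so $\cM(X)$ is closed under taking sections.

\begin{theorem}[{\cite[Theorem 3.3]{BKN}}]\label{thm:BKN}
Every finitely generated group of bounded automata embeds in the permutational wreath product $\cM(X)\wr\Sym(S)$, for some finite sets $X$ and $S$.
\end{theorem}

For the groups of most interest to us this theorem is not needed.

\begin{example}\label{ex:grig}
The Grigorchuk group $\Gamma$ acts on $\{0,1\}^*$ and has four generators. One changes the first bit. The others are indexed by $j\in\ZZ/3$, and change the bit after the first $0$ unless the number of $1$s before that $0$ is congruent to $j$. The group $\Gamma$ is an infinite $2$-group of intermediate growth \cite{Gr80,Gr84}. Read words in blocks of three, so that $X=\{0,1\}^3$, and take $o=111$. The first generator is then of kind (A) and the others are of kind (B). Hence $\Gamma\le\cM(X)$.

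For an odd prime $p$, the Gupta-Sidki group is an infinite $p$-group \cite{GS}. It is generated by one element of kind (A) and one of kind (B), with $X=\ZZ/p$.
\end{example}

\begin{theorem}\label{thm:bounded}
Every finitely generated group of bounded automata embeds in $\Aut(Y)$, and in $2V$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:BKN} it suffices to embed $G=\cM(X)\wr\Sym(S)$. This group acts faithfully on $S\times X^*$. It is generated by the permutations of the register, together with the maps which apply an element of kind (A) or (B) when the register has a given value. With $O=\{o\}$, these maps and their inverses are foldable by Proposition \ref{prop:moves}. So $G\le\cF(S,X,O)$, and $G$ embeds in $\Aut(Y)$ by Corollary \ref{cor:embed}.

The lifts extend to an action of $G$ on $S\times\cC_\infty$ by prefix maps. For $g\in\cM(X)$ and $v\in X^*$ we have
\begin{equation}\label{eq:section}
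g\,\pi_v=\pi_{g(v)}\,g|_v
\end{equation}
on $\cC$, and therefore on $\cC_\infty$. If $g(v)\ne v$ then $g$ maps the non-empty set $\pi_v(\cC_\infty)$ to the disjoint set $\pi_{g(v)}(\cC_\infty)$. Thus $\cM(X)$ acts faithfully on $\cC_\infty$, and $G$ acts faithfully on $S\times\cC_\infty$. Lemma \ref{lem:dV} completes the proof.
\end{proof}

\begin{corollary}\label{cor:burnside}
The groups $\Aut(Y)$ and $2V$ contain finitely generated groups of intermediate growth, and infinite finitely generated $p$-groups for every prime $p$.
\end{corollary}

\subsection{Further subgroups of Brin-Thompson groups}

Prefix maps need not preserve size, so in $dV$ the operations $\pi_y$ are themselves available. We give two applications.

R\"over's group \cite{Rov} consists of the homeomorphisms $u_i\zeta\mapsto v_i\,g_i(\zeta)$ of $\{0,1\}^\omega$, where $(u_i)$ and $(v_i)$ are finite complete prefix codes of the same size and $g_i\in\Gamma$. We call the list of rows $(u_i,g_i,v_i)$ a \emph{table}.

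\begin{theorem}
R\"over's group embeds in $2V$.
\end{theorem}
\begin{proof}
Take $X$ and $o$ as in Example \ref{ex:grig}. Let $S$ be the set of binary words of length at most two, and let $\Gamma$ act on $D=S\times\cC_\infty$ by $g(s,c)=(g(s),g|_s(c))$. This action is faithful. For a bit $z$ define
\[\lambda_z(s,c)=\begin{cases}(zs,c)&\text{if }|s|\le1,\\ (\ew,\pi_{zs}(c))&\text{if }|s|=2,\end{cases}\]
where in the second case $zs$ is regarded as one letter of $X$. The prefix maps $\lambda_0$ and $\lambda_1$ are injective and their images partition $D$. By \eqref{eq:section}, $g\lambda_z=\lambda_{g(z)}\,g|_z$. Define $\lambda_u$ for binary words $u$ by composition.

A table now determines the bijective prefix map $\lambda_{u_i}(\delta)\mapsto\lambda_{v_i}(g_i\delta)$ of $D$. Expanding a row $(u,g,v)$ into the two rows $(uz,\,g|_z,\,v\,g(z))$ changes neither this map nor the element of R\"over's group. Any two tables for the same element have a common expansion, and products are computed row by row after expansion. So we obtain a homomorphism. If a table acts trivially on $D$ then $\lambda_{u_i}(D)=\lambda_{v_i}(D)$ for all $i$, whence $u_i=v_i$ and then $g_i=1$. Now apply Lemma \ref{lem:dV}.
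\end{proof}

In a Higman-Thompson group the characteristics of \cite[Section 6]{BDR} prevent an element of infinite order from being conjugate to its $n$th power, for $n\ge2$. In $3V$ there is no such restriction.

\begin{theorem}
For every $n\ge2$ the group $BS(1,n)=\langle\phi,t\mid t\phi t^{-1}=\phi^n\rangle$ embeds in $3V$.
\end{theorem}
\begin{proof}
Let $X=\ZZ/n$ and $o=0$. Let $a$ add $1$ to the first letter, let $b$ add $1$ to the letter after the first non-zero letter, and put $\theta=ba^{-1}\in\cM(X)$. Then $\theta(zw)=(z-1)\,a(w)$ for $z\ne1$, and $\theta(1w)=0\,b(w)$. As $a^n=1$, it follows that
\[\theta^j\pi_0=\pi_{-j}\,a^j\quad(0\le j<n)\qquad\text{and}\qquad\theta^n\pi_0=\pi_0\theta.\]
By induction the orbit of the word $0^m$ has $n^m$ elements, so $\theta$ has infinite order. Also the sets $\theta^j\pi_0(\cC_\infty)$, for $0\le j<n$, partition $\cC_\infty$. Hence
\[\phi(c,\zeta)=(\theta c,\zeta),\qquad t(c,j\zeta)=(\theta^j\pi_0c,\zeta)\quad(0\le j<n)\]
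define bijective prefix maps of $\cC_\infty\times X^\omega$, with $t\phi=\phi^nt$.

By Lemma \ref{lem:dV} we obtain a homomorphism from $BS(1,n)=\ZZ[1/n]\rtimes\ZZ$ to $3V$. Since $\phi$ has infinite order, the kernel meets $\ZZ[1/n]$ trivially, and so centralises it. But $\ZZ[1/n]$ is its own centraliser, so the kernel is trivial.
\end{proof}

\section{The root problem}\label{sec:roots}

Fix an integer $p\ge2$. We shall construct a foldable permutation $\psi$ whose orbits are finite, of unbounded lengths, all coprime to $p$. On each orbit some power of $\psi$ is then a $p^k$th root of $\psi$. The work lies in showing that these powers together form a foldable map. For this we use several blanks, so that a run of blanks can carry information.

\subsection{The permutation $\psi$}

Let
\[B=\{0_d,1_d\mid 0\le d<p\},\qquad H=\{h_d\mid0\le d<p\},\qquad X=B\cup H,\]
and let the blanks be the letters $0_d$. We call $d$ the \emph{label} of $0_d$, $1_d$ and $h_d$. Letters of $B$ also have a \emph{bit}, $0$ or $1$. Take $S=H$ and identify $(s,w)\in S\times X^*$ with the word $ws$. Thus we work with the set $X^*H$ of words which end in $H$.

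Define permutations $a$ and $b$ of $X^*H$ as follows. The map $a$ changes the bit of the first letter, if this letter is in $B$, and otherwise does nothing. The map $b$ finds the first non-blank letter $x$. If $x$ is the last letter then $b$ does nothing. Otherwise it acts on $x$ and the next letter by the cycles
\begin{equation}\label{eq:b}
(\,1_d0_c,\ 1_d1_c\,)\qquad\text{and}\qquad(\,h_dh_0,\ 1_dh_0,\ 1_dh_1,\ \ldots,\ 1_dh_{p-1}\,),
\end{equation}
for all $c$ and $d$, and fixes all other pairs. Put $\psi=ab$.

Under \eqref{eq:b} the first letter of a pair stays non-blank, and a second letter in $H$ stays in $H$. So $b$ is well defined. It is foldable by part 4 of Proposition \ref{prop:moves}, together with parts 1 and 3 when the second letter is in the register. The same holds for $b^{-1}$, and $a$ is foldable by part 2. Thus $\psi\in\cF(S,X,O)$.

Every element of $X^*H$ can be written uniquely as
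\begin{equation}\label{eq:normal}
v\,h_c\,h_0^{\,n-j}\,z,\qquad v\in B^j,\quad 0\le j\le n,
\end{equation}
where the word $z$, which may be empty, does not begin with $h_0$. We call $j$ its \emph{depth}. Let $\Omega(d,n,z)$ be the set of words \eqref{eq:normal}, with the given $n$ and $z$, whose first letter has label $d$. A word of depth $j$ in this set is specified by $j$ bits and by the labels in positions $2,\ldots,j+1$. Hence $\Omega(d,n,z)$ has
\[M_n=1+2p+\cdots+(2p)^n\]
elements. Note that $M_n\equiv1\bmod p$.

\begin{lemma}\label{lem:orbit}
The orbits of $\psi$ are the sets $\Omega(d,n,z)$.
\end{lemma}
\begin{proof}
Consider the action of $b$ on the word \eqref{eq:normal}. If the first bit $1$ occurs before the end of $v$, then $b$ changes the next bit. If it is the last bit of $v$, then the word lies in a cycle of length $p+1$. This cycle consists of one word of depth $j-1$ with all bits $0$, and $p$ words of depth $j$, and these words all have the same labels in positions $1,\ldots,j$. If all bits are $0$ and $j<n$, then the word lies in such a cycle between depths $j$ and $j+1$. If all bits are $0$ and $j=n$, then it is fixed. In every case $d$, $n$ and $z$ are unchanged. So $\Omega=\Omega(d,n,z)$ is invariant under $b$, and clearly also under $a$.

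On $\Omega$ the map $a$ fixes only the word of depth $0$, so is a product of $(M_n-1)/2$ transpositions. For each $j$ with $1\le j\le n$, the map $b$ has $p^j(2^{j-1}-1)$ cycles of length two at depth $j$, and $p^{j-1}$ cycles of length $p+1$ between depths $j-1$ and $j$. Write each of the latter as a product of $p$ transpositions. Then $b$ is a product of
\[\sum_{j=1}^np^j2^{j-1}=(M_n-1)/2\]
transpositions, and $\psi$ is a product of $M_n-1$ transpositions.

Regard these transpositions as the edges of a graph on $\Omega$. Any two bit strings of length $j$ are joined by a sequence of moves which change either the first bit or the bit after the first $1$. (This is the Gray code, and follows by induction on $j$.) So every word of depth $j\ge1$ is joined to one with bits $0^{j-1}1$, and hence to one of depth $j-1$. The graph is therefore connected. As it has $M_n-1$ edges, it is a tree.

Finally, the product of the edges of a tree, in any order, is a single cycle: each successive transposition joins two different cycles of the partial product, and so merges them.
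\end{proof}

\subsection{Components and ponds}

Fix $k\ge1$ and put $N=p^k$ and $E=M_{k-1}$. Call a word \emph{deep} if its depth is at least $k$, and \emph{shallow} otherwise. The \emph{address} of a deep word is the sequence of labels in positions $2,\ldots,k+1$. For an address $\delta$, let $\sigma_\delta$ be the map on deep words which overwrites these labels by $\delta$. Whether a word is deep, its address, and the effect of $\sigma_\delta$ all involve only its first $k+1$ letters. So the corresponding sets and maps are foldable, by parts 1 and 2 of Proposition \ref{prop:moves}.

Let $\Omega=\Omega(d,n,z)$, with $n\ge k$. The \emph{component} $P_\delta$ is the set of deep words in $\Omega$ with address $\delta$. There are $N$ components, and $\Omega$ contains exactly $E$ shallow words. An \emph{arc} is a set of consecutive elements of the $\psi$-cycle $\Omega$. Following \cite{BDR}, we call the maximal arcs of shallow words \emph{ponds}.

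\begin{lemma}\label{lem:ponds}
Let $n\ge k$.
\begin{enumerate}
\item Each component is an arc, and $\sigma_{\delta'}$ maps $P_\delta$ bijectively onto $P_{\delta'}$, preserving the order along the arcs.
\item The cyclic order of the components, and the number of shallow words between each component and the next, do not depend on $n$ or $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e_\delta$ be the word in $P_\delta$ of depth $k$ with bits $0^{k-1}1$. The set $P_\delta$ is invariant under $a$. From the description of $b$ in the proof of Lemma \ref{lem:orbit}, the set $P_\delta\setminus\{e_\delta\}$ is invariant under $b$, while $b(e_\delta)\notin P_\delta$. So $e_\delta$ is the only element of $P_\delta$ which $\psi$ maps outside $P_\delta$. Since $\Omega$ is a single cycle, $P_\delta$ is an arc ending at $e_\delta$.

The bijection $\sigma_{\delta'}:P_\delta\to P_{\delta'}$ sends $e_\delta$ to $e_{\delta'}$ and commutes with $a$. The only label which $b$ ever tests or alters is that of a letter of $H$ in the second position of a pair. On $P_\delta\setminus\{e_\delta\}$ such a letter lies beyond position $k+1$. Hence $\sigma_{\delta'}$ commutes with $b$, and so with $\psi$, on this set. This proves part 1.

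The shallow words and the words $e_\delta$ all consist of $k+1$ letters followed by $h_0^{n-k}z$. On these words $\psi$ reads and rewrites only the first $k+1$ letters. Those letters also determine whether the image is shallow and, if it is not, which component contains it. This proves part 2.
\end{proof}

Fix $d$. List the addresses as $\delta_0,\delta_1,\delta_2,\ldots$, in the order in which their components are met on going repeatedly round the orbit, starting with $\delta_0=(0,\ldots,0)$. Let $g_i$ be the number of shallow words passed between the $0$th and the $i$th component. Thus $\delta_{i+N}=\delta_i$ and $g_{i+N}=g_i+E$. As $E\equiv1\bmod p$, we may fix an integer $\kappa\ge0$ such that $N$ divides $\kappa E+1$. Define
\begin{equation}\label{eq:r}
r_i=\frac{\kappa E+1}{N}-g_{i+\kappa}+g_i\qquad(0\le i<N).
\end{equation}
By Lemma \ref{lem:ponds}.2, the addresses $\delta_i$ and the integers $r_i$ do not depend on $n$ or $z$.

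\begin{lemma}\label{lem:hop}
Let $n\ge k$ and $m=(\kappa M_n+1)/N$. Then $m$ is an integer, $Nm\equiv1\bmod M_n$, and
\[\psi^m(w)=\psi^{r_i}\sigma_{\delta_{i+\kappa}}(w)\qquad\text{for all }w\in P_{\delta_i}.\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ponds}.1 the components have a common size $\ell$. So $M_n=N\ell+E$, and $m=\kappa\ell+(\kappa E+1)/N$ is an integer. The congruence is immediate. By Lemma \ref{lem:ponds}.1 again, $\sigma_{\delta_{i+\kappa}}$ advances every element of $P_{\delta_i}$ by $\kappa\ell+g_{i+\kappa}-g_i$ steps round the orbit. Adding $r_i$ gives $m$.
\end{proof}

\begin{example}
Let $p=2$ and $k=1$. The orbit $\Omega(d,1,\ew)$ is
\[h_dh_0\ \mapsto\ \underbrace{0_dh_0\ \mapsto\ 1_dh_0}_{P_0}\ \mapsto\ \underbrace{0_dh_1\ \mapsto\ 1_dh_1}_{P_1}\ \mapsto\ h_dh_0.\]
Here $N=2$ and $E=\kappa=1$, while $g_0=g_1=0$ and $g_2=1$. So $r_0=1$ and $r_1=0$. The square root $\psi^3$ of $\psi$ equals $\psi\sigma_1$ on $P_0$ and $\sigma_0$ on $P_1$. The same two formulae give $\psi^{11}$ on the deep words of an orbit of length $21$, and $\psi^{43}$ on those of an orbit of length $85$.
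\end{example}

\subsection{The root algorithm}

Let $\psi_k$ be the permutation of $X^*H$ which acts on each orbit of length $M$ as $\psi^m$, where $Nm\equiv1\bmod M$. Thus $\psi_k^N=\psi$. The following procedure computes $\psi_k$.

\begin{algorithm}\label{alg:root}
Let $w\in X^*H$, and let $d$ be the label of its first letter.
\begin{enumerate}[\bfseries Step 1:]
\item If $w$ is deep, with address $\delta_i$, output $\psi^{r_i}\sigma_{\delta_{i+\kappa}}(w)$ and stop. Here $\delta_i$ and $r_i$ are those defined for $d$ in \eqref{eq:r} and above it.
\item Otherwise, look for the least $s$ with $1\le s\le E$ such that $\psi^s(w)$ is deep. If there is one, apply Step 1 to $\psi^s(w)$, output the image of the result under $\psi^{-s}$, and stop.
\item Otherwise, find the least $M$ with $1\le M\le E$ such that $\psi^M(w)=w$. Output $\psi^m(w)$, where $m$ is the least positive integer with $Nm\equiv1\bmod M$.
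\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:roots}
For every $p\ge2$, and every mixing shift of finite type $Y$ with more than one point, the additive group $\ZZ[1/p]$ embeds in $\Aut(Y)$. In particular, $\Aut(Y)$ contains an element of infinite order which has a $p^k$th root for every $k$.
\end{theorem}
\begin{proof}
We first check that Algorithm \ref{alg:root} outputs $\psi_k(w)$. For Step 1 this is Lemma \ref{lem:hop}, and for Step 2 it follows because $\psi_k$ commutes with $\psi$. An orbit with $n\ge k$ has more than $E$ elements, of which only $E$ are shallow. So Step 3 is reached only when $n<k$. The orbit then has length $M_n\le E$, and the output is correct by definition.

For fixed $k$, the algorithm divides $X^*H$ into finitely many cases. Each case is a Boolean combination of conditions on the first $k+1$ letters, preimages of such conditions under powers of $\psi$, and fixed sets of powers of $\psi$. In each case the output is given by a fixed composite of the foldable maps $\psi^{\pm1}$ and $\sigma_\delta$. By Lemma \ref{lem:local}, $\psi_k$ is foldable. So is its inverse $\psi_k^{N-1}\psi^{-1}$. Hence $\psi_k\in\cF(S,X,O)$ for every $k$, where $S$, $X$ and $O$ do not depend on $k$.

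Every orbit length $M$ is coprime to $p$, so there is a ring homomorphism $\ZZ[1/p]\to\ZZ/M$. Let $t\in\ZZ[1/p]$ act on each orbit of length $M$ as $\psi^{\,t\bmod M}$. This is an action of the additive group on $X^*H$, in which $p^{-k}$ acts as $\psi_k$. It therefore defines a homomorphism $\ZZ[1/p]\to\cF(S,X,O)$. If $i/p^k$ lies in the kernel then $i$ is divisible by every $M_n$, so $i=0$. The theorem now follows from Corollary \ref{cor:embed}.
\end{proof}

\end{document}
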